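\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On discontinuity of optimal transport maps in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be the optimal map, for the quadratic cost, from a bounded convex domain $\Omega\subset\RR^n$ to a bounded domain $\Lambda$, each carrying a H\"older density that is bounded away from zero. Caffarelli proved that $T$ is continuous if $\Lambda$ is convex. We prove the converse for polyhedral targets in every dimension: if $\Lambda$ is a nonconvex polyhedral domain, then $T$ jumps along a hypersurface inside $\Omega$, whatever the convex source and whatever the densities.

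This follows from a local criterion that also applies to smooth targets. If $\partial\Lambda$ has a groove with profile $\psi$, and $\int_0\psi(t)t^{-2}\,dt$ exceeds a constant, then $T$ is discontinuous. The criterion is sharp up to the value of the constant. It implies that, between uniform measures, $T$ is discontinuous for a $C^1$-open and dense set of targets.
\end{abstract}

\maketitle

\section{Introduction}

The optimal transportation map (OTM) between two densities that are bounded away from zero and infinity is continuous if the target is convex, by a theorem of Caffarelli \cite{Caf92}. For other targets it is continuous off a closed null set \cite{Figalli,FigalliKim}. For smooth data this set has dimension at most $n-1$ \cite{CLLLW}, and its structure has been studied for polygonal and polyhedral targets \cite{CLL,MR26,Poly}. Whether a given target produces any discontinuity at all is a separate question.

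Throughout, $n\ge2$, and $\Omega,\Lambda\subset\RR^n$ are bounded open sets carrying probability densities $f$ and $g$. We assume that for some $M\ge1$ and $0<\alpha\le 1$,
\begin{equation}\label{data}
\diam\Omega,\ \diam\Lambda\le M,\qquad M^{-1}\le f,g\le M,\qquad [f]_{C^{0,\alpha}(\Omega)},\ [g]_{C^{0,\alpha}(\Lambda)}\le M.
\end{equation}
The basic case is that of uniform measures. We write $T$ for the OTM from $f$ to $g$ for the quadratic cost.

\begin{problem}\label{prob}
Let $\Omega$ be convex. Decide from the shape of $\Lambda$ whether $T$ is continuous in $\Omega$.
\end{problem}

Ma, Trudinger and Wang \cite{MTW} showed that on any nonconvex target one can \emph{choose} smooth densities for which $T$ is discontinuous. For given densities nonconvexity is not enough, since regularity survives small smooth perturbations of uniformly convex domains \cite{ChenFigalli}. Chodosh, Jain, Lindsey, Panchev and Rubinstein \cite{CJLPR} asked for conditions on the domains that force a discontinuity between uniform measures. They proved that in the plane it suffices for $\partial\Lambda$ to contain an arc of total curvature less than $-\pi$. Using reflections, they also found a discontinuity in the map from a rectangle to an L-shaped region, where their condition fails. Jhaveri \cite{Jhaveri} later constructed a convex planar domain for which arbitrarily small Lipschitz perturbations of the target make the map discontinuous. The question of detecting discontinuities was taken up again recently by McCann and Rakshit \cite{MR26}, who relate them to an excess Monge--Amp\`ere mass.

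We solve Problem \ref{prob} for polyhedral targets in every dimension: \emph{$T$ is continuous if and only if $\Lambda$ is convex} (Theorem \ref{polythm}). The answer depends neither on the convex source nor on the densities. Every reentrant ridge of $\Lambda$, however shallow, produces a hypersurface of jumps in the interior of $\Omega$.

This is a consequence of a local, quantitative criterion for general targets (Theorem \ref{mainthm}). In the plane, the criterion weighs the negative curvature of the boundary by the logarithm of the distance to a point. Any amount of negative curvature therefore forces a discontinuity once it is sufficiently concentrated, and we show that the logarithmic weight is the correct one. As further consequences, discontinuity is generic among $C^1$ targets, and an OTM between two nonconvex polyhedra can be a homeomorphism of the closures only if it matches their reentrant ridges.

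The proof in \cite{CJLPR} rests on the monotonicity of $T$. Our results cannot follow from monotonicity alone, since they fail for bounded measurable densities (Example \ref{rough}). We use instead a version of the Hopf boundary lemma for the Monge--Amp\`ere equation, iterated over sections whose eccentricity is not known in advance. Our integral condition is the counterpart of the Dini condition in the linear Hopf lemma; see \cite{AN}.

Section \ref{sec:crit} contains the statements, the proof of the criterion, and examples showing its sharpness. Section \ref{sec:poly} treats polyhedral domains. Three auxiliary propositions are proved in Appendix \ref{sec:app}.

\section{A local condition for discontinuity}\label{sec:crit}

By Brenier's theorem \cite{Brenier}, $T=\nabla u$ for a convex function $u$. Let $\Sigma\subset\Omega$ be the set where $u$ is not differentiable. The map $T$ has a continuous representative on $\Omega$ exactly when $\Sigma$ is empty. Suppose that $\Omega$ is convex, and set
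\[
v(y)=\sup_{x\in\Omega}\,\bigl(x\cdot y-u(x)\bigr),\qquad y\in\RR^n .
\]
Then $\partial v(\RR^n)\subset\overline\Omega$, and for $x\in\Omega$ the relations $x\in\partial v(y)$ and $y\in\partial u(x)$ are equivalent. Since $\Omega$ is convex, $v$ is an Alexandrov solution of
\begin{equation}\label{MA}
\det D^2v=\frac{g}{f(\nabla v)}\,1_\Lambda\qquad\text{in }\RR^n
\end{equation}
\cite{Caf92}. All determinants below are understood in the Alexandrov sense, and we refer to \cite{FigBook} for the standard facts about them. Wherever $u$ is differentiable in $\Omega$, its gradient lies in $\overline\Lambda$. Therefore
\begin{equation}\label{detect}
y\notin\overline\Lambda\quad\Longrightarrow\quad \partial v(y)\cap\Omega\subset\Sigma .
\end{equation}

Fix $1\le d\le n-1$, write $y=(y',y'',y_n)\in\RR^d\times\RR^{n-1-d}\times\RR$, and let
\[
E=\{y'=0,\ y_n=0\}.
\]
Let $0<R\le1$, and let $\psi$ be a nondecreasing function on $[0,R]$ with $0\le\psi(t)\le t$. We consider targets that satisfy, in some orthonormal coordinates,
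\begin{equation}\label{groove}
\{y\in B_R:\ y_n>-\psi(|y'|)\}\subset\Lambda .
\end{equation}
If $E\cap B_R$ lies on the boundary of $\overline\Lambda$, we say that $\Lambda$ has a \emph{groove} with axis $E$ and profile $\psi$. For $d=n-1$ the axis is a single point. For $d=1$ we also allow the weaker, one-sided hypothesis in which $|y'|$ is replaced by $\max(y_1,0)$.

\begin{theorem}\label{mainthm}
Let $\Omega$ be convex, and assume \eqref{data} and \eqref{groove}. Then $v$ is differentiable at every point of $E\cap B_R$. There is a constant $C_0=C_0(n,\alpha,M,R)$ such that if
\begin{equation}\label{dini}
\int_0^R\frac{\psi(t)}{t^2}\,dt>C_0,
\end{equation}
then $\nabla v(y_0)$ lies in the open set $\Omega$ for some $y_0\in E\cap B_R$. If the integral diverges, such points $y_0$ form an open dense subset of $E\cap B_R$.

In particular, if $\Lambda$ has a groove satisfying \eqref{dini}, then $T$ is discontinuous in $\Omega$, and each of these points $\nabla v(y_0)$ lies in the closure of $\Sigma$.
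\end{theorem}

By a \emph{polyhedral domain} we mean a connected open set that is the interior of a finite union of $n$-dimensional compact convex polytopes.

\begin{theorem}\label{polythm}
Let $\Omega$ be convex, let $\Lambda$ be a polyhedral domain, and assume \eqref{data}. Then $T$ is continuous in $\Omega$ if and only if $\Lambda$ is convex. If $\Lambda$ is not convex, then $\Sigma$ contains the graph of a continuous function over a nonempty open subset of a hyperplane. In particular, $\mathcal H^{n-1}(\Sigma)>0$.
\end{theorem}

\begin{cor}\label{generic}
Fix a bounded convex domain $\Omega\subset\RR^n$, and give all domains their uniform probability measures. The bounded $C^1$ domains $\Lambda$ for which the OTM from $\Omega$ to $\Lambda$ is discontinuous contain a set that is open and dense in the $C^1$ topology.
\end{cor}

To compare \eqref{dini} with the curvature condition of \cite{CJLPR}, let $n=2$ and suppose that $\Lambda\cap B_R=\{y_2>-\phi(y_1)\}\cap B_R$. Here $\phi$ is $C^2$ and convex, $\phi(0)=\phi'(0)=0$, and $\phi'\le1$. Then
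\[
\int_0^R\frac{\phi(t)}{t^2}\,dt=\int_0^R\phi''(s)\Bigl(\log\frac Rs-1+\frac sR\Bigr)ds\ge\int_0^R\phi''(s)\log\frac Rs\,ds-1 .
\]
Thus $T$ is discontinuous as soon as the signed curvature on the arc $J=\partial\Lambda\cap B_R\cap\{y_1>0\}$ satisfies
\[
\int_J\kappa_{\partial\Lambda}(y)\,\log\frac R{|y|}<-C_0-1 .
\]
This is a condition on small scales, and it does not replace the condition of \cite{CJLPR}, which detects turning on large scales.

The integral in \eqref{dini} diverges at every planar corner of interior angle greater than $\pi$, even if the sides are curved. For instance, Caffarelli's example \cite{Caf92} of two half disks joined by a rectangular bridge is discontinuous for every width of the bridge smaller than the diameter. The integral also diverges at a conical dent in any dimension. For $n\ge3$ our proof needs the axis of the groove to be straight, and we do not treat general curved reentrant edges.

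The proof uses the following notation. For a convex function $v$, a point $y$ and a subgradient $p\in\partial v(y)$, put
\[
v^y(z)=v(y+z)-v(y)-p\cdot z,\qquad Z_h(y)=\{z:\ v^y(z)+v^y(-z)\le h\}.
\]
The set $Z_h(y)$ is convex, symmetric and independent of $p$, and $tZ_h(y)\subset Z_{th}(y)$ for $0<t\le1$. Its geometry is described in Proposition \ref{App1}. We write $B_r^+=B_r\cap\{y_n>0\}$.

The idea is as follows. If a point of the axis is mapped to $\partial\Omega$, then a directional derivative of $v$ is nonnegative and vanishes at that point. At each scale the groove increases the slope of this derivative. A larger slope flattens the sets $Z_h$, so that the groove looks deeper at the next scale. Under \eqref{dini}, this feedback makes the slope infinite after finitely many scales.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The positive constants $c,C,\gamma$ below depend only on $n,\alpha,M,R$.

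\smallskip
\noindent\emph{Step 1: Choice of the point.}
Translating $\Omega$ adds a linear function to $v$, so we may assume that $v$ is $M$-Lipschitz. For $y\in\overline\Lambda$, the function $x\mapsto x\cdot y-u(x)$ has oscillation at most $M^2$ on $\Omega$. Hence
\[
v(y+z)+v(y-z)-2v(y)\ge (x_1-x_2)\cdot z-2M^2\qquad\text{for all }x_1,x_2\in\Omega .
\]
By \eqref{data} and convexity, $\Omega$ contains a ball of radius $c$, so $Z_1(y)\subset B_C$. In view of \eqref{MA} and \eqref{groove}, Proposition \ref{App1} applies with $\xi=e_n$ at every point of $E\cap B_R$, with uniform constants on $E\cap B_{R/2}$. In particular, $v$ is differentiable at these points.

By Proposition \ref{App1}(c), there is $\lambda\ge c$ such that $v^0(z)>\lambda|z|^2$ for $z\in E$ with $R/4\le|z|\le R/2$. The minimum of $v^0(z)-\lambda|z|^2$ over $E\cap\overline{B}_{R/2}$ is therefore attained at a point $y_0\in B_{R/4}$, and
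\begin{equation}\label{axis}
v^{y_0}(z)\ge\lambda|z|^2\qquad\text{for } z\in E,\ |z|\le R/4 .
\end{equation}
When $d=n-1$, we simply have $y_0=0$.

We assume that $\nabla v(y_0)\notin\Omega$ and prove that the integral in \eqref{dini} is at most $C$. Since $\psi(t)\le t$, it is enough to bound the integral over $(0,c)$. After translating both domains, replacing $R$ by $R/4$ and adding a constant to $v$, we have
\[
y_0=0,\qquad v\ge v(0)=0,\qquad \nabla v(0)=0\in\partial\Omega .
\]
From now on $Z_h=Z_h(0)$, and $h\le h_0$ with $h_0$ as in Proposition \ref{App1}.

\smallskip
\noindent\emph{Step 2: A direction of monotonicity.}
Since $\Omega$ is convex, there is a vector $\nu\ne0$ with $x\cdot\nu\ge0$ on $\Omega$. So $v$ is nondecreasing in the direction $\nu$. Let $z$ be a point of $Z_h$ whose last coordinate $z_n=\bar w(h)>0$ is largest. Then $v(z-t\nu)\le h$ for all $t\ge0$. By Proposition \ref{App1}(b), the set $\{v\le h,\ y_n\ge0\}$ lies in $CZ_h$. It is bounded, so $\nu_n>0$, and we normalize $\nu_n=1$. Taking $t=\bar w(h)$ gives
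\begin{equation}\label{oblique}
\bar w(h)\,\nu\in CZ_h .
\end{equation}
For $h=h_0$ we have $B_c\subset Z_h\subset B_C$, and thus $1\le|\nu|\le C$.

Let $S$ be the shear that fixes $\{y_n=0\}$ and sends $e_n$ to $\nu$, and put $\tilde\psi(t)=\psi(t/2)/|\nu|$. If $|y|<c$ and $-\tilde\psi(|y'|)<y_n\le0$, then $|(Sy)'|\ge|y'|/2$, so $Sy\in\Lambda$. In the one-sided case we have $(Sy)_1\ge y_1/2$, with the same conclusion. We may therefore replace $v,\Lambda,\psi,R$ by $v\circ S,\ S^{-1}\Lambda,\ \tilde\psi,\ c$. This preserves \eqref{axis} and changes only the constants in the other properties of $v$. Hence we may assume that $\nu=e_n$.

\smallskip
\noindent\emph{Step 3: Normalization.}
Let $Z_h^0=Z_h\cap\{y_n=0\}$. By \eqref{oblique},
\[
c\,\bigl(Z_h^0\times[-\bar w,\bar w]\bigr)\subset Z_h\subset C\,\bigl(Z_h^0\times[-\bar w,\bar w]\bigr).
\]
John's lemma, applied to $Z_h^0$, gives a linear map $A=A_h$ that preserves $\{y_n=0\}$ and satisfies
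\[
Ae_n=we_n\ \text{ with } w>0,\qquad B_4\subset A^{-1}Z_h\subset B_C .
\]
Set $V(y)=v(Ay)/h$. By Proposition \ref{App1}(a), $c\le(\det A)^2h^{-n}\le C$. So $\det D^2V\le C$ everywhere, and $\det D^2V\ge c$ on $A^{-1}\Lambda$. For small $h$, we have $|y|\le Ch^\gamma$ and $|\nabla v(y)|\le Ch^{\gamma^2}$ on $Z_h$, by parts (a) and (c) of that proposition. Since the densities are H\"older continuous, there is a constant $\kappa\ge c$ such that
\begin{equation}\label{pinch}
(1-\eta)\kappa\le\det D^2V\le(1+\eta)\kappa\quad\text{on }B_2\cap A^{-1}\Lambda,\qquad \eta=Ch^{\alpha\gamma^2}.
\end{equation}

Define
\[
r=\max\{|(Ay)'|:\ |y|\le1,\ y_n=0\},\qquad \delta=\frac{\psi(r/4)}{w}.
\]
Choose $q$ with $q_n=0$, $|q|=1/2$ and $|(Aq)'|=r/2$. In the one-sided case choose its sign so that $(Aq)_1>0$. For small $h$, \eqref{groove} shows that $A^{-1}\Lambda$ contains $B_2^+$ and the cylinder
\[
\{y:\ |y-y_ne_n-q|<1/4,\ -\delta<y_n\le0\}.
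\]
On this cylinder $0\le V\le1$, because $V$ is nondecreasing in $y_n$. Its volume is therefore bounded, by \eqref{upper} in the appendix. That is,
\begin{equation}\label{deltabound}
\delta\le C .
\end{equation}

Next, $Z_h\cap E\subset B_{C\sqrt h}$ by \eqref{axis}. Among the slices of the symmetric convex set $Z_h$ parallel to $E$, the central one has the largest measure. Hence
\[
ch^{n/2}\le|Z_h|\le C\,w\,r^d\,h^{(n-1-d)/2},
\]
which we rewrite as
\begin{equation}\label{feedback}
\frac rw\ge c\Bigl(\frac h{w^2}\Bigr)^{p},\qquad p=\frac{d+1}{2d}.
\end{equation}

The passage from one scale to the next is given by the following lemma. We first use it to finish the proof of the theorem.

\begin{lemma}\label{steplemma}
For each $K\ge1$ there are positive constants $\beta,\eps_*,c,C$, depending only on $n$ and $K$, with the following property. Let $V:\RR^n\to\RR$ be convex and nondecreasing in $y_n$, with
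\[
V(0)=0,\qquad 0\le V\le1\ \text{on }B_4,\qquad Z_1(0)\subset B_K,\qquad \det D^2V\le K\ \text{in }\RR^n .
\]
Let $q_n=0$, $|q|=1/2$, $0\le\delta\le K$, $\kappa\ge1/K$ and $\eta>0$, and suppose that
\[
(1-\eta)\kappa\le\det D^2V\le(1+\eta)\kappa\quad\text{on }\ B_2^+\cup\bigl(B_{1/4}(q)\cap\{y_n>-\delta\}\bigr).
\]
Suppose also that $\partial_nV\ge ay_n-\eps$ on $B_1^+$, where $a\ge0$ and $\eta^\beta\le\eps\le\eps_*$. Then $a\le2$, and
\[
\partial_nV\ge a'y_n-C\eta^\beta\quad\text{on }B_{1/8}^+,\qquad a'=\max\{c,\ a(1+c\delta)(1-C\eps)\}.
\]
\end{lemma}

\noindent\emph{Step 4: Iteration.}
By Step 3, the functions $V$ satisfy the structural hypotheses of the lemma with $K$ independent of $h$. By Proposition \ref{App1}(a), we can fix $\theta\in(0,1)$ so that $A_{\theta h}B_1\subset A_hB_{1/8}$. Let $h_*$ be a small constant, and denote by $A_k,w_k,r_k,\delta_k,\eta_k$ the quantities of Step 3 at the height $h^{(k)}=\theta^kh_*$. Using also $\theta Z_h\subset Z_{\theta h}$, we have
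\[
w_{k+1}\le w_k,\qquad cr_k\le r_{k+1}\le r_k/8 .
\]
Put $\eps_k=C_1\eta_k^\beta$. We construct numbers $m_k\ge0$ such that
\begin{equation}\label{induct}
\partial_nv\ge m_ky_n-\eps_k\,h^{(k)}/w_k\qquad\text{on }A_kB_1^+ .
\end{equation}
For $k=0$ take $m_0=0$. In terms of $V$, \eqref{induct} is the last hypothesis of the lemma, with $a=m_kw_k^2/h^{(k)}$ and $\eps=\eps_k$. Put $m_{k+1}=a'h^{(k)}/w_k^2$. We have $h^{(k)}/w_k\le\theta^{-1}h^{(k+1)}/w_{k+1}$, and $\eta_k/\eta_{k+1}$ is constant. So the conclusion of the lemma gives \eqref{induct} for $k+1$, provided $C_1$ is large. Having fixed $C_1$, we choose $h_*$ so small that the lemma applies at every step and $\sum_kC\eps_k\le1/2$. We obtain
\[
m_1\ge c,\qquad m_k\le 2h^{(k)}/w_k^2,\qquad m_{k+1}\ge m_k(1+c\delta_k)(1-C\eps_k).
\]

Let $\tilde m_k=m_k\prod_{j<k}(1-C\eps_j)^{-1}$. Then $m_k\le\tilde m_k\le2m_k$ and $\tilde m_{k+1}\ge\tilde m_k(1+c\delta_k)$. By \eqref{feedback},
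\[
\delta_k=\frac{\psi(r_k/4)}{r_k}\cdot\frac{r_k}{w_k}\ge c\,\tilde m_k^{\,p}\,\frac{\psi(r_k/4)}{r_k}.
\]
Since $\delta_k\le C$ by \eqref{deltabound}, it follows that for $k\ge1$,
\[
\tilde m_{k+1}^{-p}\le\tilde m_k^{-p}(1-c\delta_k)\le\tilde m_k^{-p}-c\,\frac{\psi(r_k/4)}{r_k}.
\]
Summing, and using that $\psi$ is nondecreasing,
\[
\int_0^{r_1/4}\frac{\psi(t)}{t^2}\,dt\le\sum_{k\ge1}\frac{4\,\psi(r_k/4)}{r_{k+1}}\le C\,\tilde m_1^{-p}\le C .
\]
As $r_1\ge c$, this is the required bound. Thus \eqref{dini} forces $\nabla v(y_0)\in\Omega$ when $C_0$ is large.

If the integral diverges, apply this conclusion in arbitrarily small balls centered on $E\cap B_R$. It shows that the points mapped into $\Omega$ are dense. They form an open set because $\nabla v$ is continuous on $E\cap B_R$. Finally, if $y_0$ is a limit of points $y_j\notin\overline\Lambda$, then the sets $\partial v(y_j)$ converge to $\nabla v(y_0)\in\Omega$. By \eqref{detect}, they lie in $\Sigma$ for large $j$.
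\end{proof}

\begin{proof}[Proof of Lemma \ref{steplemma}]
Constants now depend only on $n$ and $K$, and we may assume $\eta\le1/2$ and $\eps\le1$. The function $V$ is $1$-Lipschitz on $B_3$, so $a\le1+\eps\le2$. Moreover $B_2\subset Z_1(0)$, so $Z_1(y)\subset B_{6K}$ for $y\in B_1$ by \eqref{engulf}. The hypotheses persist if $\delta$ is multiplied by a small constant, and this affects only the value of $c$ in the conclusion. In particular we may assume $\delta\le1/16$.

We work on the half-balls $H_z=z+B_{1/8}^+$, where either $z=q-\delta e_n$, or $z_n=0$ and $|z|\le1/8$. Proposition \ref{App1} applies with uniform constants at every point of $B_1^+$ and of $\overline H_z$. So $\|V\|_{C^{1,\gamma}(\overline H_z)}\le C$ for some $\gamma\in(0,1)$, and we set $\beta=\gamma/2$. Define
\begin{align*}
W(y)&=\partial_nV(y)-ay_n,\\
b_z(y)&=V^z(y-z)-\tfrac n2(y_n-z_n)\bigl(\partial_nV(y)-\partial_nV(z)\bigr)+n(y_n-z_n).
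\end{align*}
Barriers of this kind come from the affine invariance of the equation and are standard in the boundary theory; see for instance \cite{CLW}. We have $b_z(y)\ge V^z(y-z)$ on $\overline H_z$. Hence, by Proposition \ref{App1}(c), there is a constant $c_1>0$ such that
\begin{equation}\label{barrier}
b_z\ge0\ \text{on }\overline H_z,\qquad b_z\ge c_1\ \text{on the curved part of }\partial H_z,\qquad b_z(z+te_n)\le2nt
\end{equation}
for $0\le t\le1/8$. For $0\le\sigma,m\le C$, the function $W+\sigma b_z-my_n$ has the form required in Proposition \ref{App2}, with $X=\bigl(1-\frac n2\sigma(y_n-z_n)\bigr)e_n$. It therefore satisfies the minimum principle on $H_z$ up to an error $C\eta^\beta$.

Put $\tau=\min\{c_1/(4n),1/8\}$, and reduce $\delta$ by a constant factor so that $\delta\le\tau/2$. Let
\[
Q=\{|y|\le3/4,\ y_n\ge\tau/2\},\qquad m=\min_Q\,(W+\eps)\in[0,2].
\]

\smallskip
\noindent\emph{The groove gives a lower bound for $W$ at one point of $Q$.}
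Take $z=q-\delta e_n$. Since $\partial_nV\ge0$, we have $W\ge a\delta$ on the flat part of $\partial H_z$, and $W\ge-\eps$ on all of $\overline H_z$. By \eqref{barrier},
\[
W+\frac{a\delta}{c_1}\,b_z\ge a\delta-\eps\qquad\text{on }\partial H_z .
\]
The minimum principle, evaluated at $z+\tau e_n\in Q$, gives $W(z+\tau e_n)\ge a\delta/2-C\eps$. In addition, $\partial_nV(e_n/2)\ge2V(e_n/2)\ge c_2>0$ by Proposition \ref{App1}(c). So
\begin{equation}\label{somewhere}
\max_QW\ge\max\{a\delta/2,\ c_2-a\}-C\eps .
\end{equation}

\smallskip
\noindent\emph{The lower bound spreads over $Q$.}
Let $y\in Q$. By Proposition \ref{App1}(c) with $\xi=\pm e_n$, a section $G=y+\{V^y<c\}$ satisfies $B_{c'}(y)\subset G\subset B_1^+$. Let $U$ solve $\det D^2U=\kappa$ in $G$ with $U=V$ on $\partial G$. The boundary values are affine. Hence $|U-V|\le C\eta$ by the comparison principle, and Pogorelov's interior regularity theorem shows that $U$ is smooth, with $cI\le D^2U\le CI$ on $B_{c'/2}(y)$. Since $V$ is convex, difference quotients with step $\sqrt\eta$ give $|\nabla U-\nabla V|\le C\sqrt\eta$ on $B_{c'/4}(y)$.

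On this ball, $\partial_nU-ay_n+\eps+C\sqrt\eta$ is therefore a nonnegative solution of the uniformly elliptic equation $U^{ij}\partial_{ij}(\cdot)=0$, where $(U^{ij})=(D^2U)^{-1}$. Harnack's inequality along a chain of boundedly many such balls yields $\max_Q(W+\eps)\le Cm+C\sqrt\eta$. With \eqref{somewhere},
\begin{equation}\label{everywhere}
m\ge c\max\{a\delta,\ c_2-a\}-C\eps .
\end{equation}

\smallskip
\noindent\emph{The lower bound on $Q$ improves the slope.}
Let $z_n=0$ and $|z|\le1/8$, and consider
\[
\Phi=W+\frac{\eps+\tau m}{c_1}\,b_z-my_n .
\]
On the flat part of $\partial H_z$ we have $\Phi\ge\partial_nV\ge0$. On the curved part, $\Phi\ge(W+\eps)+m(\tau-y_n)$. This is nonnegative if $y_n\le\tau$. It is also nonnegative if $y_n>\tau$, since then $y\in Q$. The minimum principle and \eqref{barrier} give
\[
W(z+te_n)\ge\Bigl(\frac m2-C\eps\Bigr)t-C\eta^\beta,\qquad 0\le t\le1/8 .
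\]
These segments cover $B_{1/8}^+$. By \eqref{everywhere}, the asserted inequality thus holds with slope
\[
a+c\max\{a\delta,\ c_2-a\}-C\eps .
\]
If $a\le c_2/2$ and $\eps_*$ is small, this slope is at least $a(1+c\delta)+c$. If $a>c_2/2$, it is at least $a(1+c\delta-C\eps)$. In both cases it is at least $a'$, after adjusting the constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\mathcal T$ be the set of $C^1$ domains $\Lambda$ for which $\partial v(y)\subset\Omega$ at some point $y\notin\overline\Lambda$. By \eqref{detect}, $T$ is discontinuous for every $\Lambda\in\mathcal T$.

Let $\Lambda_k\to\Lambda\in\mathcal T$. The potentials $u_k$ are uniformly Lipschitz, so by uniqueness in Brenier's theorem they converge uniformly on $\Omega$ to $u$, up to additive constants. Then $v_k\to v$ uniformly. For large $k$ we get $\partial v_k(y)\subset\Omega$ and $y\notin\overline\Lambda_k$. Thus $\mathcal T$ is open.

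Given any $\Lambda$, a $C^1$-small change near one boundary point makes $\Lambda\cap B_{3R}=B_{3R}^+$ for some $R\le1$. Take $d=n-1$ and a smooth cutoff $\chi$ that equals $1$ on $[0,R]$ and vanishes on $[2R,\infty)$. For small $\eps,t_0>0$, choose a smooth $\psi$ that vanishes near $0$, with $0\le\psi'\le\eps$ and $\psi(t)\ge\eps t/2$ for $t\ge t_0$. Replace the flat piece of the boundary by the graph $y_n=-(\chi\psi)(|y'|)$. This is a change of size $O(\eps)$ in $C^1$. The numbers $M$ and $R$ do not depend on $t_0$, while the integral in \eqref{dini} is at least $\frac\eps2\log(R/t_0)$. For small $t_0$, Theorem \ref{mainthm} gives $\nabla v(0)\in\Omega$, so the new domain belongs to $\mathcal T$.
\end{proof}

\subsection{Examples}

The first example shows that, for $d=1$ and in every dimension, \eqref{dini} is sharp up to the value of $C_0$, even for uniform measures. The second shows that some regularity of the densities is needed. The convexity of $\Omega$ cannot be dropped either, as the identity map shows.

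\begin{example}\label{sharp}
Let $\psi\in C^1[0,1]$ with $\psi(0)=\psi'(0)=0$ and $\psi'$ nondecreasing and concave. We claim that if
\[
I=\int_0^1\frac{\psi(t)}{t^2}\,dt
\]
is smaller than an absolute constant, then there is a bi-Lipschitz OTM between uniform measures, from a convex domain to a domain that coincides with $\{y_n>-\psi(|y_1|)\}$ in $B_{1/2}$. The constant $M$ depends only on $n$.

Taking products with a cube reduces the claim to $n=2$. We use the classical representation of planar solutions by holomorphic functions; see \cite{RS} for related examples. Let $\phi(s)=\chi(s)\psi(|s|)$, where $\chi$ is a fixed cutoff supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. By concavity, $\phi'$ has modulus of continuity $C\psi'$, and $\int_0^1\psi'(t)\,dt/t\le2I$. Hence the holomorphic function
\[
F(\zeta)=-\frac1\pi\int_\RR\frac{\phi(\sigma)}{\sigma-\zeta}\,d\sigma,\qquad \zeta=s+it,\ t>0,
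\]
satisfies $|F'|\le CI\le1/2$, and its imaginary part has boundary values $-\phi$. Write $\zeta+F(\zeta)=G+iH$, so that $G_s=H_t\ge1/2$ and $G_t=-H_s$. The maps
\[
x=(G(s,t),\,t),\qquad y=(s,\,H(s,t))
\]
are bi-Lipschitz from $\{t>0\}$ onto $\{x_2>0\}$ and $\{y_2>-\phi(y_1)\}$, and they have the same Jacobian. The form $y\cdot dx$ is closed, and $dx\cdot dy=H_t(ds^2+dt^2)$ is positive definite. So $x\mapsto y$ is an area-preserving gradient of a convex function. Its restriction to the half-disk of radius $10$ centered at $x(0,0)$ is the required OTM.

For instance, let $\psi'(t)=\eps\min(t/t_0,1)$ with $\eps$ small. This is a reentrant corner of slope $\eps$, rounded at the scale $t_0$. Continuity is possible if $t_0\ge e^{-c/\eps}$. By Theorem \ref{mainthm}, it is impossible if $t_0\le e^{-C/\eps}$.
\end{example}

\begin{example}\label{rough}
Let $\Omega=B_1^+\subset\RR^2$ and $u(x)=\frac12|x|^2-\eps x_2|x|$. For small $\eps$, the Hessian of $u$ is uniformly close to the identity. So $\nabla u$ is a bi-Lipschitz OTM from the uniform measure on $\Omega$ to a measure whose density lies between two positive constants. Since $\nabla u(x_1,0)=(x_1,-\eps|x_1|)$, the target has a reentrant corner at the origin. Its density is discontinuous there.
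\end{example}

\section{Polyhedral domains}\label{sec:poly}

Call a boundary point of a polyhedral domain $\Lambda$ \emph{reentrant} if, in some orthonormal coordinates centered at that point,
\begin{equation}\label{reent}
B_R\cap\{y_n>-a|y_1|\}\subset\Lambda,\qquad B_R\cap\{y_1=y_n=0\}\subset\partial\Lambda
\end{equation}
for some $0<a,R\le1$. Let $\mathcal R(\Lambda)$ be the closure of the set of reentrant points. By Proposition \ref{App3}, this set is nonempty unless $\Lambda$ is convex.

Condition \eqref{reent} describes a groove with $d=1$ and $\psi(t)=at$. So Theorem \ref{mainthm} shows that, for every convex source, $\nabla v$ carries an open dense subset of each reentrant ridge into the interior of the source. For the L-shaped target this was observed in \cite[\S3]{CJLPR}. We now show that $T$ jumps between the adjacent faces and the rest of the target.

\begin{proof}[Proof of Theorem \ref{polythm}]
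If $\Lambda$ is convex, then $T$ is continuous by \cite{Caf92}. Otherwise we have \eqref{reent}. Let $E=\{y_1=y_n=0\}$, and consider the finitely many hyperplanes spanned by the facets of the polytopes defining $\Lambda$. By Theorem \ref{mainthm}, we can choose $y_0\in E\cap B_R$ with $\nabla v(y_0)\in\Omega$, and such that each of these hyperplanes through $y_0$ contains $E$.

Near $y_0$, the complement of $\Lambda$ is then the product of $E$ with a finite union of closed planar sectors contained in $\{y_n\le-a|y_1|\}$. Take one of the two outermost rays of these sectors. Together with $E$ it spans a hyperplane $\Pi$, and $\Lambda$ contains an open half-ball centered at $y_0$ and bounded by $\Pi$. Let $P\subset\Pi\cap\partial\Lambda$ be a small relatively open ball, close to $y_0$ and disjoint from $E$. Near each point of $P$, the set $\overline\Lambda$ coincides with a closed half-space $\Pi^+$ bounded by $\Pi$. By Proposition \ref{App1}, $v$ is differentiable at every point of $P$ and strictly convex along $P$. Since $P$ is close to $y_0$, we have $\nabla v(P)\subset\Omega$.

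We claim that $\nabla v(P)\subset\Sigma$. Let $y\in P$ and $x=\nabla v(y)$, and suppose that $u$ is differentiable at $x$. Then all gradients of $u$ near $x$ lie in $\overline\Lambda$ and close to $y$, hence in $\Pi^+$. Every subdifferential is the convex hull of limits of gradients, so $\partial u(\tilde x)\subset\Pi^+$ for $\tilde x$ near $x$. But if $\tilde y\notin\Pi^+$ is close to $y$, then any $\tilde x\in\partial v(\tilde y)$ is close to $x$ and satisfies $\tilde y\in\partial u(\tilde x)$. This contradiction proves the claim.

The component of $\nabla v$ tangent to $\Pi$ is continuous and injective on $P$. By invariance of domain, it is a homeomorphism onto an open subset of $\RR^{n-1}$. The set $\nabla v(P)$ is a continuous graph over this open set.
\end{proof}

For two nonconvex smooth planar domains, Wolfson and Urbas found a curvature obstruction to the OTM being a diffeomorphism up to the boundary; see \cite{Wolfson,Urbas} and the proof in \cite{CJLPR}. Because Theorem \ref{mainthm} is local, it gives a combinatorial obstruction for polyhedra.

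\begin{cor}\label{twopoly}
Let $\Omega$ and $\Lambda$ be polyhedral domains, not necessarily convex, and assume \eqref{data}. If $T$ extends to a homeomorphism $\overline\Omega\to\overline\Lambda$, then $T(\mathcal R(\Omega))=\mathcal R(\Lambda)$. In particular, if $n=2$, the two polygons have the same number of reentrant vertices.
\end{cor}

\begin{proof}
By invariance of domain, $T(\Omega)=\Lambda$. Let $y$ be a reentrant point of $\Lambda$, and suppose that $x=T^{-1}(y)\notin\mathcal R(\Omega)$. Choose an open cube $Q$ centered at $x$ and disjoint from $\mathcal R(\Omega)$. For small $R$, the wedge in \eqref{reent} is carried by $T^{-1}$ into a single component $\Omega'$ of $\Omega\cap Q$.

This component is a polyhedral domain. A reentrant point of $\Omega'$ would lie in the open cube $Q$ and would be reentrant for $\Omega$. So there is none, and $\Omega'$ is convex by Proposition \ref{App3}. The restriction of $T$ is the OTM from $\Omega'$ to $T(\Omega')$ for the renormalized densities. By Theorem \ref{mainthm}, some point of the axis in \eqref{reent} is a subgradient of $u$ at a point of $\Omega'$. As $u$ is $C^1$ in $\Omega$, this point of $\partial\Lambda$ belongs to $T(\Omega)=\Lambda$, which is absurd.

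Thus $T^{-1}(\mathcal R(\Lambda))\subset\mathcal R(\Omega)$. The opposite inclusion follows because $T^{-1}$ is also optimal.
\end{proof}

\appendix
\section{}\label{sec:app}

We begin with three facts about a convex function $v:\RR^n\to\RR$. First, suppose that $\det D^2v\ge1/K$ on an open convex set $G$, and that $v$ differs from an affine function by at most $h$ on $G$. John's lemma and the interior gradient bound for convex functions give
\begin{equation}\label{upper}
|G|\le C(n,K)\,h^{n/2}.
\end{equation}

Second, suppose that $\det D^2v\le K$ in $\RR^n$ and that the graph of $v$ contains no line. Then
\begin{equation}\label{lower}
|Z_h(y)|\ge c(n,K)\,h^{n/2}\qquad\text{for all }y\in\RR^n,\ h>0 .
\end{equation}
Indeed, by Caffarelli's lemma on centered sections \cite{CafBdry}, there is an affine function $\ell$ with $\ell(y)=v(y)+h/2$ such that $G=\{v<\ell\}$ is bounded and has center of mass $y$. Alexandrov's maximum principle gives $h^n\le CK|G|^2$. For $z\in\frac1n(G-y)$, both points $y\pm z$ lie in $\overline G$, so $z\in Z_h(y)$.

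Third, let $y=\lambda y_1+(1-\lambda)y_2$ with $0<\lambda<1$, and suppose that $v^y(y_i-y)\le h$ for $i=1,2$. For $z\in Z_h(y_1)$, convexity gives $v^y(\lambda z)+v^y(-\lambda z)\le3\lambda h+2(1-\lambda)h\le 3h$. Hence
\begin{equation}\label{engulf}
Z_h(y_1)\subset\tfrac3\lambda Z_h(y);\qquad\text{in particular, }\ Z_h(y_1)\subset6Z_h(y)\ \text{ if }y_1\in y+Z_h(y).
\end{equation}

The next proposition is a pointwise form of Caffarelli's boundary theory \cite{CafBdry}. That theory was extended to the exterior of convex sets by Andriyanova and Chen \cite{AC}; see also \cite{MR23}. We prove the version that we need. The one-dimensional argument in part (c) is in the spirit of Forzani and Maldonado \cite{FM}.

\begin{prop}\label{App1}
Let $v:\RR^n\to\RR$ be convex, let $y\in\RR^n$, $|\xi|=1$ and $K\ge1$. Assume that $Z_1(y)\subset B_K$, that $v$ is $K$-Lipschitz on $B_{1/K}(y)$, and that
\[
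\det D^2v\le K\ \text{ in }\RR^n,\qquad \det D^2v\ge1/K\ \text{ on }\{y+z:\ |z|<1/K,\ z\cdot\xi>0\}.
\]
Then $v$ is differentiable at $y$. There are constants $c,C>0$ and $h_0,\theta_0,\gamma\in(0,1)$, depending only on $n$ and $K$, such that the following hold for $0<h\le h_0$ and $Z_h=Z_h(y)$.
\begin{enumerate}
\item[(a)] $ch^{n/2}\le|Z_h|\le Ch^{n/2}$, \ $Z_{\theta_0h}\subset\frac12Z_h$, \ and $Z_h\subset B_{Ch^\gamma}$.
\item[(b)] $\{z:\ z\cdot\xi\ge0,\ v^y(z)\le h\}\subset CZ_h$.
\item[(c)] If $|z|\le1$ and $z\cdot\xi\ge0$, then $v^y(z)\ge c|z|^{1/\gamma}$. If $|z|\le c$, then every subgradient of $v$ at $y+z$ lies within $C|z|^\gamma$ of $\nabla v(y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Until differentiability is proved, $v^y$ is formed with an arbitrary subgradient. Since $Z_1$ is bounded, the graph of $v$ contains no line, so \eqref{lower} holds.

(a) Let $h\le1$. The upper volume bound follows from \eqref{upper}, applied to the half of $y+K^{-2}Z_h$ that lies in the half-ball.

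Let $\theta_0=4^{-N-1}$, and suppose that $z\in Z_{\theta_0h}$ but $2z\notin Z_h$. Put $\phi(s)=v^y(sz)$. Then $\phi(\pm1)\le\theta_0h$, and we may assume $\phi(2)>h/2$. For $0\le j\le N$ let $k_j=4^j\theta_0h$, and choose $s_j\in[1,2]$ with $\phi(s_j)=k_j$. For some $j$ we have $s_{j+1}-s_j\le1/N$. Let $y_1=y+s_jz$. If $t>0$ and $tz\in Z_{k_j}(y_1)$, then $\phi(s_j+t)\le3k_j$, so $t\le1/N$. On the other hand $z\in Z_{k_j}$, and \eqref{engulf} with $y_2=y-z$ gives $Z_{k_j}(y_1)\subset9Z_{k_j}$.

Up to a factor $n$, the volume of a symmetric convex body is the length of its central chord in the direction $z$ times the measure of its projection along $z$. Therefore
\[
ck_j^{n/2}\le|Z_{k_j}(y_1)|\le\frac CN|Z_{k_j}|\le\frac CNk_j^{n/2},
\]
which is false for large $N$. So $Z_{\theta_0h}\subset\frac12Z_h$, and iteration gives $Z_h\subset B_{Ch^\gamma}$.

(b) Call this convex set $G$. It contains one half of $Z_h$, and $Z_h\subset B_{1/K}$ for small $h$. If $z\in G\cap B_{1/K}$ and $z\notin tZ_h$ with $t$ large, then the convex hull of $z$ and this half has volume at least $ct|Z_h|$. So $t\le C$, by \eqref{upper} and (a). Thus $G\cap B_{1/K}\subset CZ_h$. For small $h_0$ we have $CZ_h\subset B_{1/(2K)}$, and convexity gives $G\subset CZ_h$.

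(c) The lower bound follows from (a) and (b). Let $e$ be a unit vector with $e\cdot\xi\ge0$. By \eqref{engulf}, the hypotheses hold at $y+te$ for $0\le t\le c$, with $6K$ in place of $K$. Apply (b) there with $h=v^{y+te}(se)$. We get a constant $L\ge1$ such that
\begin{equation}\label{balance}
v^{y+te}(-se/L)\le v^{y+te}(se),\qquad 0\le s,t\le c .
\end{equation}
Put $\phi(s)=v^y(se)\ge0$. For small $t>0$, let $k\ge\phi(t)/t$ be the slope of $\phi$ given by a subgradient at $y+te$. With $s=2Lt$, \eqref{balance} reads
\[
\phi(-t)+2kt\le\phi((2L+1)t)-2Lkt .
\]
Hence $\phi((2L+1)t)\ge(2L+2)\phi(t)$. Iterating, and decreasing $\gamma$ if necessary, we find $\phi(t)\le Ct^{1+\gamma}$. Also $\phi(-t)\le\phi(Lt)$, by \eqref{balance} at $y$. Thus $0\le v^y(z)\le C|z|^{1+\gamma}$ for $|z|\le c$. This gives differentiability at $y$ and, by convexity, the bound on the subgradients.
\end{proof}

When $\det D^2V$ is constant, the function $\Phi$ below solves the linearized equation. The following substitute requires no derivative of the right-hand side.

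\begin{prop}\label{App2}
Let $D\subset B_1$ be open and convex. Let $V$ be convex on $\overline D$ with $\|V\|_{C^{1,\gamma}(\overline D)}\le K$, where $0<\gamma\le1$, and suppose that $(1-\eta)\kappa\le\det D^2V\le(1+\eta)\kappa$ in $D$ for some $\kappa,\eta>0$. Let $X$ be an affine vector field and $\ell$ an affine function, with coefficients bounded by $K$. Then
\[
\Phi=X\cdot\nabla V-\tfrac2n(\dv X)\,V+\ell
\]
satisfies $\min_{\overline D}\Phi\ge\min_{\partial D}\Phi-C(n,K,\gamma)\,\eta^{\gamma/2}$.
\end{prop}

\begin{proof}
Since $\|\Phi\|_{C^{0,\gamma}}\le C$, we may assume that $t=\sqrt\eta$ is small. On the convex set $D_t=\{y\in D:\dist(y,\partial D)>t\sup_{B_1}|X|\}$, define
\[
V_t(y)=\det(I+t\,DX)^{-2/n}\,V\bigl(y+tX(y)\bigr)+t\ell(y).
\]
This function is convex, $V_t-V=t\Phi+O(t^{1+\gamma})$, and
\[
\det D^2V_t\le(1+\eta)\kappa\le\det D^2\bigl((1+3\eta)V\bigr).
\]
By the comparison principle, $V_t-(1+3\eta)V$ attains its minimum over $\overline D_t$ on $\partial D_t$. Dividing by $t$ gives $\Phi\ge\min_{\partial D_t}\Phi-Ct^\gamma$ on $D_t$. Every point of $\overline D\setminus D_t$ lies within $Ct$ of $\partial D$, so the H\"older bound on $\Phi$ completes the proof.
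\end{proof}

The last proposition is a polyhedral version of Tietze's theorem on local convexity.

\begin{prop}\label{App3}
A polyhedral domain $\Lambda$ with no reentrant point is convex.
\end{prop}

\begin{proof}
Consider the arrangement of hyperplanes spanned by the facets of the defining polytopes, and call their intersections flats. The set $F=\RR^n\setminus\Lambda$ is a union of closed $n$-dimensional cells of this arrangement. Let $a,b,c$ be points in general position with $[a,b]\cup[b,c]\subset\Lambda$. Here general position means that the triangle $\Delta=abc$ is nondegenerate, misses the flats of codimension at least three and is transverse to the others, while its sides miss the flats of codimension two and are transverse to the hyperplanes. We claim that $[a,c]\subset\Lambda$.

If not, $[a,c]$ meets the interior of $F$, so $F$ meets the relative interior of $\Delta$. A generic affine function close to the height above the side $[a,c]$ attains its maximum over $F\cap\Delta$ at a single point $y$, and $y$ lies in the relative interior of $\Delta$. Near $y$, the set $F\cap\Delta$ is then a cone with vertex $y$ contained in a sector of angle less than $\pi$. So $y$ lies on a flat $E$ of codimension two. By general position, every hyperplane of the arrangement through $y$ contains $E$, so near $y$ the set $F$ is the product of this cone with $E$. Hence $y$ is reentrant, contrary to the hypothesis.

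Any two points of $\Lambda$ are joined by a polygonal path in $\Lambda$. After a small perturbation, all triples of its vertices are in general position, and the claim lets us remove the intermediate vertices one at a time. It follows that $\overline\Lambda$ is convex, and so is its interior $\Lambda$.
\end{proof}

\end{document}
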